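\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\N}{\mathrm{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fd}{\mathfrak{d}}
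\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{On quadratic twists of abelian $L$-values modulo $p$ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study the indivisibility by an odd prime $p$ of abelian $L$-values over an arbitrary totally real field $F$. We prove that every totally odd character of $F$ of order prime to $p$ has infinitely many quadratic twists with vanishing cyclotomic $\mu$-invariant. Let $\psi$ be a character of parity $(-1)^k$ whose square is not congruent to a power of the cyclotomic character. We prove that $L(1-k,\psi\chi)$ is a $p$-adic unit for infinitely many quadratic characters $\chi$, whose local components can be prescribed. It follows that, for every $\psi$ of this parity and every even $n\ge4$ prime to $p$, infinitely many twists by characters of order $n$ have unit $L$-value. We make no assumption on $F$ and need no initial example.
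\end{abstract}

\maketitle

\section{Introduction}

Much of the Iwasawa theory of abelian fields rests on two non-vanishing theorems for Dirichlet $L$-values modulo a prime $p$. The theorem of Ferrero and Washington \cite{FW} says that $\mu$-invariants vanish. The theorem of Washington \cite{Wa} says that almost all twists of a critical value by characters of the cyclotomic $\ZZ_\ell$-extension, $\ell\ne p$, are $p$-adic units.

Neither theorem is known over a general totally real field. As far as we know, two much weaker questions have also remained open there. Does a given character have even one quadratic twist with $\mu=0$? Does it have even one twist, by a character of prescribed order, whose $L$-value is a $p$-adic unit?

The aim of this article is to answer the first question in general, and the second for twists of even order, with an exception in order two. The main results are Theorems \ref{MT1} and \ref{MT2}.

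\subsection{}
We fix a totally real field $F$, an odd prime $p$ and an isomorphism $\CC\simeq\overline{\QQ}_p$. A \emph{character} of $F$ is a complex character $\psi$ of $G_F$ of finite order. We write $\bar\psi$ for its reduction, with values in $\overline{\FF}_p^\times$, and $\omega$ for the mod $p$ cyclotomic character. Let $\cQ$ be the group of totally even characters $\chi$ with $\chi^2=1$. We write $G_v$ for a decomposition group at $v$, and $L_S(s,\psi)$ for the $L$-function without its Euler factors at $S$.

\begin{theorem}\label{MT1}
Let $k\ge1$, and let $\psi$ be a character of $F$ which takes the value $(-1)^k$ at every complex conjugation. Assume that $\bar\psi^2$ is not a power of $\omega$. Let $S$ be a finite set of finite places which contains those above $p$ and those at which $\psi$ ramifies. For each $v\in S$ let $\chi_v$ be a character of $G_v$ with $\chi_v^2=1$. Then the following assertions are equivalent.
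\begin{itemize}
\item[(i)] For each $v\in S$ the character $\bar\psi\omega^{k-1}\chi_v$ of $G_v$ is non-trivial.
\item[(ii)] There is a $\chi\in\cQ$ with $\chi|_{G_v}=\chi_v$ for all $v\in S$ such that $L_S(1-k,\psi\chi)$ is a $p$-adic unit.
\item[(iii)] There are infinitely many such $\chi$.
\end{itemize}
\end{theorem}

Condition (i) excludes at most one $\chi_v$ at each place, so it can always be met. It also makes the omitted Euler factors units. Hence the primitive value $L(1-k,\psi\chi)$ is a unit for infinitely many $\chi\in\cQ$. For twists of larger even order the hypothesis on $\bar\psi^2$ disappears.

\begin{corollary}\label{MC1}
Let $k\ge1$, and let $\psi$ be any character of $F$ which takes the value $(-1)^k$ at every complex conjugation. Let $n\ge4$ be even and prime to $p$. Then $L(1-k,\psi\chi)$ is a $p$-adic unit for infinitely many totally even characters $\chi$ of order exactly $n$.
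\end{corollary}

\subsection{}
To state the results on class groups, let $\theta$ be a character of order prime to $p$. Let $F_\theta$ be the field that it cuts out, and $F_{\theta,n}$ the $n$-th layer of the cyclotomic $\ZZ_p$-extension of $F_\theta$. We set
\[
A_n(\theta):=({\rm Cl}(F_{\theta,n})\otimes\ZZ_p)\otimes_{\ZZ_p[\Gal(F_\theta/F)]}\ZZ_p[\theta]
\]
and write $\mu(\theta)$ for the $\mu$-invariant of $\varprojlim_nA_n(\theta)$. Iwasawa's conjecture predicts that $\mu(\theta)$ always vanishes.

\begin{theorem}\label{MT2}
Let $\theta$ be any totally odd character of $F$ of order prime to $p$. Then $\mu(\theta\chi)=0$ for infinitely many $\chi\in\cQ$.
\end{theorem}

When Theorem \ref{MT1} applies, the groups themselves vanish.

\begin{corollary}\label{MC2}
Let $\theta$ be a totally odd or totally even character of order prime to $p$ such that $\bar\theta^2$ is not a power of $\omega$.
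\begin{itemize}
\item[(i)] There are infinitely many $\chi\in\cQ$ with $A_n(\theta\chi)=0$ for all $n\ge0$.
\item[(ii)] There is an infinite tower $F=M_0\subset M_1\subset\cdots$ of totally real quadratic extensions with $A_0(\theta|_{G_{M_i}})\simeq A_0(\theta)$ for all $i$.
\end{itemize}
\end{corollary}

\begin{corollary}\label{MC3}
If $p\equiv3\pmod4$, then $F$ has infinitely many cyclic quartic CM-extensions $K$ such that every layer of the cyclotomic $\ZZ_p$-extension of $K$ has relative class number prime to $p$.
\end{corollary}

\begin{remark}
Over $\QQ$, the indivisibility of quadratic twists has been studied by Hartung \cite{Ha}, Horie \cite{Hor}, Kohnen and Ono \cite{KO}, Bruinier \cite{Br} and Wiles \cite{Wi2}, among others. Over totally real fields, the earlier results known to us concern the relative class numbers of quadratic CM-extensions. Naito \cite{Na} imposes a condition on $\zeta_F(-1)$, and Takai \cite{Ta} takes $p$ large or assumes an initial example. Ho\`ang \cite{Ho} has recently obtained counting results, by computing initial examples for many real quadratic fields and by treating certain cyclic fields of $p$-power degree. The hypothesis of an initial example also appears in \cite{LM}. It is needed because the relevant Eisenstein series could vanish identically modulo $p$. Our main task is to exclude this possibility.
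\end{remark}

\begin{remark}
Theorem \ref{MT1} omits finitely many residual characters up to quadratic twist, among them the powers of $\omega$. For these we prove Corollary \ref{MC1} and Theorem \ref{MT2}, but not the existence of a quadratic twist with unit value. We also make no attempt to count the twists.
\end{remark}

\subsection{}
The proof compares two facts about twisting by a character $\kappa$ of order $p$ and prime conductor $\fq$.

The first is analytic (Proposition \ref{test}). For a totally even character $\eta$ there is a finite set $\cD$ of non-trivial quadratic characters, \emph{independent of $\fq$}, such that one of the values $L(-1,\eta\kappa\chi)$ with $\chi\in\cD$ divides $L(-1,\eta\kappa)$. The reason is that an Eisenstein series of weight $5/2$, once divided by its content, loses its level at $\fq$ modulo $p$. The condition that this imposes on $\fq$ is modelled on that of Taylor and Wiles \cite{TW}. We also use a bound of Sturm's type \cite{St}, which we prove by a count in the style of Okounkov \cite{Ok}, and a change of local square class in the spirit of \cite{Br}.

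The second is algebraic. By Wiles's proof of the main conjecture \cite{Wi1}, each $L$-value is up to a unit the determinant of a two-term complex. Twisting by $\kappa$ perturbs its differential by a Bockstein map. This way of reading congruences for $L$-values from a square presentation follows Burns, Kurihara and Sano \cite[\S5]{BKS}. We show that a single prime $\fq$ can realize arbitrary Bockstein maps for finitely many twists at once (Proposition \ref{cheb}). For one representation, cochains and commutators are used to control Bockstein maps by Xu \cite[\S4]{Xu}, who attributes the device to work of OpenAI and of Fan and Wan.

If all quadratic twists were divisible by $p$, the second fact would give a $\kappa$ for which every $\chi\in\cD$ is more divisible than the trivial twist. This contradicts the first fact.

\subsection{}
We end the introduction by fixing notation. Let $d=[F:\QQ]$, let $\fd$ be the different of $F$, and let $\val$ be the valuation on $\CC\simeq\overline{\QQ}_p$ with $\val(p)=1$. The words `integral' and `unit', applied to complex numbers, refer to $\val$. We fix a primitive $p$-th root of unity $\zeta$ and set
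\[ \varepsilon:=\zeta-1. \]
A root of unity is congruent to $1$ modulo $\varepsilon$ if and only if its $p$-th power is $1$.

We identify characters with Hecke characters so that $\psi(v)$ is the value at an arithmetic Frobenius. For a finite set $S$ of finite places, $G_S$ is the Galois group of the maximal extension of $F$ unramified outside $S$ and infinity. We write $\cQ_S$ for the group of $\chi\in\cQ$ that are trivial on $G_v$ for all $v\in S$, and $S_\chi$ for the union of $S$ with the set of places at which $\chi$ ramifies. For $\xi\in F^\times$, the character of $F(\sqrt\xi)/F$ is $\chi_\xi$.

\section{Preliminaries concerning Hilbert modular forms}

\subsection{Fourier expansions}
Let $\bA$ be the ad\`ele ring of $F$, and $\be=\prod_v\be_v$ the character of $\bA/F$ with $\be_v(x)=e^{2\pi ix}$ at real places. The metaplectic double cover $\Mp(\bA)$ of $\SL_2(\bA)$ contains $\SL_2(F)$ and the upper unipotent matrices $n(x)$.

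For $j\in\frac12\ZZ_{\ge0}$, let $M_j$ be the union, over congruence subgroups $\Gamma$, of the spaces $M_j(\Gamma)$ of holomorphic Hilbert modular forms of parallel weight $j$. Strong approximation identifies $M_j$ with a space of automorphic forms on $\Mp(\bA)$. Thus, for finite $v$, the group $\Mp(F_v)$ acts on the graded ring $\bigoplus_jM_j$. In integral weight it acts through $\SL_2(F_v)$. Each form has an expansion
\[ f=\sum_\xi c(\xi,f)\,e^{2\pi i\Tr(\xi z)}, \]
where $\xi$ runs over zero and the totally positive elements of a lattice in $F$. For $x\in F_v$, the element $n(x)$ multiplies $c(\xi,f)$ by $\be_v(\xi x)$.

We use three standard facts about forms of integral weight $j\ge1$.
\begin{itemize}
\item[(M1)] For fixed $\Gamma$ one has $\dim M_j(\Gamma)=O(j^d)$ (see \cite{Fr}).
\item[(M2)] $M_j$ is spanned by forms whose coefficients lie in the ring of integers of a number field (see \cite[\S5]{DR}).
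\item[(M3)] If $n$ is prime to $p$ and $f\in M_j(\Gamma(n))$ has integral coefficients, then so has $f|\gamma$ for each $\gamma\in\SL_2(\cO_F)$. This is the $q$-expansion principle; see \cite[\S6]{Ra}, together with \cite{DP} if $p$ ramifies in $F$, and \cite[\S1.6]{Ka} if $F=\QQ$.
\end{itemize}

For $f\ne0$ we set $\val(f):=\min_\xi\val(c(\xi,f))$. The minimum exists in integral weight, because by (M2) one can write $f$ in terms of integral forms with linearly independent reductions. It then exists in general, as one sees on multiplying by $\sum_{x\in\cO_F}e^{2\pi i\Tr(x^2z)}$, which is invertible as a formal series over $\ZZ$.

Fix a total order on the additive group $F$ such that $\Tr\xi<\Tr\xi'$ implies $\xi<\xi'$. Let $\nu(f)$ be the least $\xi$ with $\val(c(\xi,f))=\val(f)$. Then
\[ \val(fg)=\val(f)+\val(g),\qquad\nu(fg)=\nu(f)+\nu(g), \]
and forms with distinct values of $\nu$ are linearly independent.

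\subsection{Two lemmas}
Neither lemma restricts the level at $p$.

\begin{lemma}\label{inv}
If $v\nmid p$ is finite and $g\in\Mp(F_v)$, then $\val(gf)=\val(f)$ for every form $f$.
\end{lemma}

\begin{proof}
After squaring $f$ we may assume that its weight is integral. Let $B_m$ be the graded ring of forms of integral weight fixed by the principal congruence subgroup of level $p^m$ in $\SL_2(\cO_F\otimes\ZZ_p)$. Taking the minimum over homogeneous components extends $\val$ to a valuation on the fraction field of $B_m$.

On $B_0$ this valuation is invariant under $\SL_2(\cO_v)$, by (M3), and under all $n(x)$ with $x\in F_v$. These generate $\SL_2(F_v)$. Now $B_0$ is the ring of invariants of a finite group acting on $B_m$. Hence $\val|_{B_0}$ has only finitely many extensions to $B_m$, and $\SL_2(F_v)$ permutes them. A group generated by divisible subgroups acts trivially on any finite set, so each extension is fixed.
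\end{proof}

\begin{lemma}\label{sturm}
For each congruence subgroup $\Gamma$ there is a constant $C$ such that $\Tr\nu(h)\le Cj$ for all integers $j\ge1$ and all non-zero $h\in M_j(\Gamma)$.
\end{lemma}

\begin{proof}
Choose $c_1,\dots,c_d\in\cO_F$ whose squares form a $\QQ$-basis of $F$, and set $c_0=0$. For a large integer $m$, the weight one forms
\[ t_i:=\Bigl(\sum_{x\in c_i+m\cO_F}e^{2\pi\sqrt{-1}\Tr(x^2z)}\Bigr)^2 \]
satisfy $\nu(t_i)=2c_i^2$. After shrinking $\Gamma$ we may assume that they lie in $M_1(\Gamma)$.

Write $\nu(h)=\sum_{i=1}^dx_i\nu(t_i)$ and set $X=\max|x_i|$. It suffices to show that $X=O(j)$, so we may assume that $n<X\le n+1$ for an integer $n\ge1$. Consider the products
\[ h^at_0^{b_0}t_1^{b_1}\cdots t_d^{b_d}\qquad(0\le a\le n/j,\quad0\le b_1,\dots,b_d\le n), \]
with $b_0$ chosen to make the weight $(d+1)n$. Since $X>n$, they have distinct values of $\nu$. Hence $(n/j)\,n^d\le\dim M_{(d+1)n}(\Gamma)$, and (M1) gives $n=O(j)$.
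\end{proof}

\section{Eisenstein series of weight $5/2$}

\subsection{Statement of the result}
In this section $\eta$ is a totally even character such that $\rho:=\bar\eta\omega^2$ is non-trivial. We fix a finite set $S$ of finite places containing those which divide $2p\fd$ or the conductor of $\eta$.

\begin{proposition}\label{test}
There is a finite subset $\cD$ of $\cQ_S\setminus\{1\}$ such that the following holds for all but finitely many places $\fq$. Suppose that
\begin{equation}\label{qcond}
\N\fq\equiv1\pmod p,\qquad\eta(\fq)^{2p}\ne1,\qquad\chi(\fq)=1\ \text{ for all }\chi\in\cD.
\end{equation}
Let $\kappa$ be a character of order $p$ and conductor $\fq$ which is trivial on $G_v$ for all $v\in S$. Then for some $\chi\in\cD$ one has
\[ \val L_S(-1,\eta\kappa\chi)\le\val L_S(-1,\eta\kappa). \]
\end{proposition}

\subsection{Fourier coefficients}
We first recall the construction of the Eisenstein series. Let $\Omega$ be the Weil representation of $\Mp(F_v)$ with $\Omega(n(b))\varphi(x)=\be_v(bx^2)\varphi(x)$. The lifts $t$ of the matrices $m(a)=\diag(a,a^{-1})$ form an abelian group, and
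\[ \Omega(t)\varphi(x)=\gamma(t)|a|^{1/2}\varphi(ax) \]
for a character $\gamma$ of finite order. A lift $w$ of the Weyl element acts by a multiple of a Fourier transform, so $\gamma(wtw^{-1})=\gamma(t)$. For finite $v\nmid2\fd$ we regard $K_v=\SL_2(\cO_v)$ as the subgroup of $\Mp(F_v)$ above it that fixes the characteristic function of $\cO_v$, and we take $w\in K_v$. Then $\gamma$ is trivial on $m(\cO_v^\times)$.

For a totally even character $\lambda$, let $I_v$ be the space of smooth functions on $\Mp(F_v)$ with
\[ f(n(x)tg)=\gamma(t)\lambda_v(a)|a|^{5/2}f(g). \]
For finite $v$ we give $\cO_v$ volume one and set
\[ W_\xi(f):=\int_{F_v}f(wn(x))\be_v(-\xi x)\,dx. \]
Every Schwartz function of $x$ has the form $f(wn(x))$ for some $f\in I_v$ with $f(1)=0$.

Suppose that $v\nmid2\fd$ and that $\lambda$ is unramified at $v$. Let $f_v^\circ$ be the vector equal to $1$ on $K_v$, and put $X=\lambda(v)\N v^{-2}$. Then $W_\xi(f_v^\circ)=0$ for $\xi\notin\cO_v$. For $0\ne\xi\in\cO_v$ and $m=\lfloor\ord_v(\xi)/2\rfloor$, the classical evaluation (see \cite{Co}, \cite{Sh}) is
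\begin{equation}\label{unr}
W_\xi(f_v^\circ)=\frac{1-X^2}{1-\chi_\xi(v)X}\Bigl(\sum_{i=0}^m(\N v\,X^2)^i-\chi_\xi(v)X\sum_{i=0}^{m-1}(\N v\,X^2)^i\Bigr).
\end{equation}
Here $\chi_\xi(v)=0$ if $\chi_\xi$ ramifies at $v$. In particular $W_1(f_v^\circ)=1+X$.

Let $\Sigma$ be a finite set of finite places containing those which divide $2p\fd$ or the conductor of $\lambda$. Form $f=\bigotimes_vf_v$ from the vectors of weight $5/2$ at the real places, the vectors $f_v^\circ$ outside $\Sigma$, and arbitrary $f_v\in I_v$ for $v\in\Sigma$. The Eisenstein series of $f$ converges absolutely and defines a form $E(f)\in M_{5/2}$. The map $f\mapsto E(f)$ is $\Mp(F_v)$-equivariant for $v\in\Sigma$. Unfolding the Bruhat decomposition and using \eqref{unr} gives, for totally positive $\xi$,
\begin{equation}\label{coef}
c(\xi,E(f))=C_0\,(\N\xi)^{3/2}\,L_\Sigma(2,\lambda\chi_\xi)\,P(\xi)\prod_{v\in\Sigma}W_\xi(f_v).
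\end{equation}
The constant $C_0\ne0$ is independent of $\xi$ and of the $f_v$. The factor $P(\xi)$ is $p$-integral, vanishes unless $\xi\in\cO_v$ for all $v\notin\Sigma$, and satisfies $P(1)=1$. The constant term vanishes if $f_v(1)=W_0(f_v)=0$ for some $v\in\Sigma$.

\subsection{The choice of local vectors}\label{local}
The characters $\rho$ and $\rho\omega^{-1}$ are non-trivial, the second because it is odd. A group is not the union of two proper subgroups. We may therefore fix a place $\fl\notin S$ with
\[ \rho(\fl)\ne1\qquad\text{and}\qquad\rho(\fl)\ne\omega(\fl). \]
Let $\fq\notin S\cup\{\fl\}$ satisfy the first two conditions in \eqref{qcond}, and let $\kappa$ be as in Proposition \ref{test}. We take
\[ \lambda:=(\eta\kappa)^{-1},\qquad\Sigma:=S\cup\{\fl,\fq\}. \]

For $v\in S$ the space $I_v$ does not depend on $\kappa$. We fix $f_v$ with $f_v(1)=0$ such that $\xi\mapsto W_\xi(f_v)$ is the characteristic function of $(\cO_v^\times)^2$.

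At $\fl$, put $N=\N\fl$ and $X=\lambda(\fl)N^{-2}$. Since $X$ reduces to $\rho(\fl)^{-1}$, both $1-X$ and $N^{-1}-X$ are units. Restriction to $K_\fl$ identifies the vectors fixed by the first congruence subgroup with the functions on $\mathbb{P}^1(\cO_F/\fl)$. Here the finite point $x$ corresponds to $wn(x)$, the point $\infty$ to the identity, and $f_\fl^\circ$ to the constant function $1$. Writing $\delta_x$ for the characteristic function of $x$, we set
\[ f_\fl:=N\delta_0+\delta_\infty-f_\fl^\circ. \]
Then $f_\fl(wn(x))=N\mathbf{1}_{\fl\cO_\fl}(x)-\mathbf{1}_{\cO_\fl}(x)$. So $W_\xi(f_\fl)$ is $1$ if $\ord_\fl\xi=-1$ and is $0$ otherwise. As $K_\fl$ is doubly transitive on the projective line, there is a $g_\fl\in K_\fl$ with $g_\fl f_\fl=N\delta_0+\delta_1-f_\fl^\circ$. For finite $x$ one has $W_1(\delta_x)=N^{-1}$, and so
\begin{equation}\label{switch}
W_1(g_\fl f_\fl)=N^{-1}-X\quad\text{is a unit.}
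\end{equation}

With these vectors fixed, we write $E(f_\fq)$ for the Eisenstein series attached to $f_\fq\in I_\fq$. The next lemma removes $\fq$ from the level modulo $p$.

\begin{lemma}\label{old}
There is a vector $f_\fq$, fixed by the group $J$ of matrices in $K_\fq$ that are upper unipotent modulo $\fq$, such that $E=E(f_\fq)$ is non-zero and
\[ \val(gE-E)>\val(E)\qquad\text{for all }g\in K_\fq. \]
\end{lemma}

\begin{proof}
Let $B$ be the preimage of the Borel subgroup. The space $I_\fq^J$ has a basis $f_+,f_-$, supported on $BwJ=Bwn(\cO_\fq)$ and on $BJ$ respectively, with $f_+(w)=f_-(1)=1$. For $a\in\cO_\fq^\times$ one has $m(a)f_\pm=\lambda_\fq(a)^{\mp1}f_\pm$. These two characters of $\cO_\fq^\times$ have order $p$, and so are distinct.

Let $\varpi$ be a uniformizer and $t$ a lift of $m(\varpi)$. The Hecke operator $U=\sum_{x\in\cO_\fq/\varpi^2}n(x)t$ preserves $I_\fq^J$ and commutes with $m(\cO_\fq^\times)$. Hence $Uf_\pm=\alpha_\pm f_\pm$. We evaluate $Uf_-$ at $1$, where all terms are equal, and $Uf_+$ at $w$, where only $x=0$ contributes. This gives
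\[ \alpha_-=\gamma(t)\lambda_\fq(\varpi)\N\fq^{-1/2},\qquad\alpha_+=\gamma(t)\lambda_\fq(\varpi)^{-1}\N\fq^{5/2}. \]
Both are units, and $\alpha_+/\alpha_-\equiv\eta(\fq)^2$ modulo $\varepsilon$. Since $\eta(\fq)^{2p}\ne1$, we obtain
\begin{equation}\label{gap}
\val(\alpha_+-\alpha_-)<\val(\varepsilon).
\end{equation}

The form $E_+=E(f_+)$ is non-zero, because $W_1(f_+)=1$ and so $c(1,g_\fl E_+)\ne0$ by \eqref{coef} and \eqref{switch}. Let $g_i$ run over $1$ and the elements $n(x)w$ with $x\in\cO_\fq/\varpi$. These represent the cosets in $K_\fq/m(\cO_\fq^\times)J$. Set
\[ f_\fq:=\sum_ig_if_+,\qquad E:=E(f_\fq)=\sum_ig_iE_+. \]
The vector $f_\fq-f_+$ is fixed by $J$, and $m(\cO_\fq^\times)$ acts on it by $\lambda_\fq$. It is therefore a multiple of $f_-$, and
\[ (U-\alpha_-)E=(\alpha_+-\alpha_-)E_+. \]
So $E\ne0$. By Lemma \ref{inv} and \eqref{gap} we have $\val(E)<\val(\varepsilon)+\val(E_+)$.

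On the other hand, each $g\in K_\fq$ permutes the cosets, so $gE=\sum_i\zeta_ig_iE_+$ with $\zeta_i^p=1$. Lemma \ref{inv} now gives $\val(gE-E)\ge\val(\varepsilon)+\val(E_+)$.
\end{proof}

\subsection{The proof of Proposition \ref{test}}
Take $E$ as in Lemma \ref{old}. It is fixed by the first congruence subgroup of $K_\fq$, of index $m$ say. Let $h$ be the product of the forms $(gE)^2$ as $g$ runs over the $m$ cosets. Then $h$ is fixed by $K_\fq$. Away from $\fq$ the vectors of \S\ref{local} have levels independent of $\fq$ and $\kappa$. Hence $h\in M_{5m}(\Gamma)$ for a congruence subgroup $\Gamma$ that does not depend on $\fq$ or $\kappa$.

Lemma \ref{old} shows that $\nu(gE)=\nu(E)$, so $\nu(h)=2m\,\nu(E)$. By Lemma \ref{sturm} we have $\Tr\nu(E)\le5C/2$, where $C$ depends only on $\Gamma$. In view of \eqref{coef}, the element $\nu(E)$ lies in the finite set
\[
\Xi:=\{\xi\in\fl^{-1}:\ \xi\gg0,\ \ \Tr\xi\le5C/2,\ \ \ord_\fl\xi=-1,\ \ \xi\in(\cO_v^\times)^2\text{ for }v\in S\}.
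\]
We define $\cD:=\{\chi_\xi:\xi\in\Xi\}$. Its members lie in $\cQ_S$ and ramify at $\fl$, and it is independent of $\fq$ and $\kappa$.

Now assume all of \eqref{qcond}, and that the elements of $\Xi$ are units at $\fq$. Put $\xi=\nu(E)$. Then $\xi=a^2$ with $a\in\cO_\fq^\times$, and a change of variable gives $W_1(m(a)f_\fq)=\lambda_\fq(a)^{-1}W_\xi(f_\fq)$. For $E'=g_\fl\,m(a)E$, Lemma \ref{inv} gives
\[ \val c(\xi,E)=\val(E)=\val(E')\le\val c(1,E'). \]
We insert \eqref{coef} on both sides and cancel the non-zero factor $C_0W_\xi(f_\fq)$. Since $\N\xi$ is a unit and $P(\xi)$ is integral, \eqref{switch} yields
\[ \val L_\Sigma(2,\lambda\chi_\xi)\le\val L_\Sigma(2,\lambda). \]
The Euler factors omitted on the two sides agree at $S\cup\{\fq\}$. At $\fl$ they are $1$ and the unit $1-X$. So the same inequality holds for the primitive values.

Finally, the conductor $\mathfrak f$ of $\chi_\xi$ is prime to $p$ and to the conductor of $\lambda$. The root numbers of $\lambda\chi_\xi$ and $\lambda$ thus differ by a root of unity $u$, and the functional equation gives
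\[
\frac{L(2,\lambda\chi_\xi)}{L(2,\lambda)}=u\,(\N\mathfrak f)^{-3/2}\,\frac{L(-1,\eta\kappa\chi_\xi)}{L(-1,\eta\kappa)}=u\,(\N\mathfrak f)^{-3/2}\,\frac{L_S(-1,\eta\kappa\chi_\xi)}{L_S(-1,\eta\kappa)}.
\]
This proves Proposition \ref{test}, with $\chi=\chi_\xi$.\qed

\section{Determinants and Bockstein maps}

\subsection{Square presentations}\label{square}
Let $\Sigma$ be a finite set of finite places containing those above $p$. Let $\mathcal R$ be a complete noetherian local ring with finite residue field $\FF$ of characteristic $p$. Let $\Theta:G_\Sigma\to\mathcal R^\times$ be a continuous character whose reduction $\bar\Theta$ is totally even and non-trivial.

The complex $R\Gamma(G_\Sigma,\mathcal R(\Theta))$ is perfect and commutes with base change \cite[Prop.~1.6.5]{FK}. The cohomology of $\FF(\bar\Theta)$ vanishes outside degrees one and two. In those degrees it has the same dimension $r$, by the global Euler characteristic formula. Hence the complex has a minimal representative
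\[ \mathcal R^r\xrightarrow{\ A\ }\mathcal R^r \]
in degrees one and two, unique up to isomorphism. The entries of $A$ lie in the maximal ideal, and the standard bases reduce to bases of $H^1$ and $H^2$ of $\FF(\bar\Theta)$. We call $A$ a \emph{matrix for} $\mathcal R(\Theta)$.

If $v\notin\Sigma$ and $\bar\Theta(v)\ne\omega(v)$, then inflation from $G_\Sigma$ to $G_{\Sigma\cup\{v\}}$ is a quasi-isomorphism. Indeed, its cone is a shift of the cohomology of the residue field at $v$ with coefficients in $\mathcal R(\Theta)(-1)$. We use this identification without further comment.

\begin{proposition}\label{det}
Let $\theta$ be a totally even character of $G_\Sigma$ with $\bar\theta\omega^2\ne1$. Let $R$ be the ring of integers of a finite extension of $\QQ_p$ containing its values, and $A$ a matrix for $R(\theta)(2)$. Then
\[ \val\det A=\val L_\Sigma(-1,\theta). \]
\end{proposition}

\begin{proof}
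The assertion does not depend on $R$. If the order of $\theta$ is prime to $p$, it says that $H^2(G_\Sigma,\ZZ_p[\theta](\theta)(2))$ has length $\val L_\Sigma(-1,\theta)$ over $\ZZ_p[\theta]$. This is the standard consequence of the main conjecture \cite[Th.~1.3 and 1.4]{Wi1}. One descends from the $\Sigma$-ramified Iwasawa module, which has no non-zero finite submodule.

In general write $\theta=\theta_0\theta_1$, with $\theta_0$ of order prime to $p$ and $\theta_1$ of order $p^n>1$. Set $\cO=\ZZ_p[\theta_0]$ and $\Delta=\Gal(F_{\theta_1}/F)$. Let $D\in\cO[\Delta]$ be the determinant of a matrix for $\cO[\Delta](\theta_0)(2)$, where $G_\Sigma$ acts on $\cO[\Delta]$ through $\Delta$. By Shapiro's lemma, the first case over the totally real field $F_{\theta_1}$ gives
\[ \sum_{j\bmod p^n}\val\theta_1^j(D)=\sum_{j\bmod p^n}\val L_\Sigma(-1,\theta_0\theta_1^j). \]
Over the subfield of index $p$ it gives the same equality for the sums over $p\mid j$. We subtract. On each side the remaining terms are conjugate over the unramified field $\QQ_p(\theta_0)$, and so have equal valuations. Hence $\val\theta_1(D)=\val L_\Sigma(-1,\theta)$.
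\end{proof}

\subsection{Prescribing Bockstein maps}
Let $\eta$ be totally even, put $\rho=\bar\eta\omega^2$, and let $\FF$ be the field generated by the values of $\rho$. Let $S$ contain the places above $p$ and those at which $\eta$ ramifies. We assume the following conditions.
\begin{itemize}
\item[(a)] For every $v\in S$ one has $\rho\ne\omega$ on $G_v$.
\item[(b)] The $S$-class group of $F$ is trivial, and no non-trivial power of $\rho$ is trivial on $G_v$ for all $v\in S$.
\item[(c)] $S$ contains a place $v_1$, unramified for $\eta$, with $\N v_1\equiv1\pmod p$, $\rho(v_1)\ne1$ and $\eta(v_1)^{2p}\ne1$.
\end{itemize}
For $\chi\in\cQ_S$ we set
\[ V_\chi=\FF(\rho\chi),\qquad V_\chi^*=\FF(\omega\rho^{-1}\chi),\qquad H^i_\chi=H^i(G_{S_\chi},V_\chi). \]

\begin{proposition}\label{cheb}
Let $\cE$ be a finite subset of $\cQ_S$, and for each $\chi\in\cE$ let $\beta_\chi:H^1_\chi\to H^2_\chi$ be any $\FF$-linear map. Then there are infinitely many places $\fq$, each with a homomorphism $u:G_F\to\FF_p$, such that
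\begin{itemize}
\item[(i)] $\N\fq\equi v1\pmod p$, $\rho(\fq)\ne1$, $\eta(\fq)^{2p}\ne1$, and $\chi(\fq)=1$ for all $\chi\in\cE$;
\item[(ii)] $u$ ramifies exactly at $\fq$ and vanishes on $G_v$ for all $v\in S$;
\item[(iii)] $u\cup x=\beta_\chi(x)$ in $H^2(G_{S_\chi\cup\{\fq\}},V_\chi)=H^2_\chi$ for all $\chi\in\cE$ and $x\in H^1_\chi$.
\end{itemize}
\end{proposition}

\begin{proof}
By (a) and local duality, $H^2(G_v,V_\chi)=0$ for $v\in S$. The same holds for $v\in S_\chi\setminus S$, where $V_\chi^*$ is ramified. So Poitou--Tate duality pairs $H^2_\chi$ perfectly with the space $Y_\chi$ of classes in $H^1(G_{S_\chi},V_\chi^*)$ that are locally trivial at $S_\chi$.

Let $\Sigma$ be the union of $S$ and the sets $S_\chi$, and put $M=F(\mu_p,(\cO_{F,\Sigma}^\times)^{1/p})$. Complex conjugation acts by $-1$ on $\Gal(M/F(\mu_p))$, so $M\cap F^{\rm ab}=F(\mu_p)$. By (c) we may thus choose $\tau\in G_F$ which is trivial on $M$ and agrees on $F^{\rm ab}$ with a Frobenius element at $v_1$. Then
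\[ \omega(\tau)=1,\qquad\rho(\tau)\ne1,\qquad\eta(\tau)^{2p}\ne1,\qquad\chi(\tau)=1\ \ (\chi\in\cE). \]

For each $\chi\in\cE$ choose cocycles $x_i^\chi$ and $y_j^\chi$ representing bases of $H^1_\chi$ and $Y_\chi$. Since $\tau-1$ is invertible on $V_\chi$, we can arrange that $x_i^\chi(\tau)=0$. The class of $x_i^\chi\cup y_j^\chi$ in $H^2(G_{S_\chi},\FF(1))$ is locally trivial at $S_\chi$. As the $S$-class group is trivial, this group embeds in ${\rm Br}(F)[p]\otimes\FF$, and so the class is zero. Choose continuous $1$-cochains $e_{ij}^\chi$ on $G_{S_\chi}$ with
\[ de_{ij}^\chi=x_i^\chi\cup y_j^\chi. \]

We first show that the values of these cochains can be prescribed. Let $H\subset G_F$ be the common kernel of $\omega$, $\rho$ and the characters in $\cE$. Its index is prime to $p$. The modules $V_\chi$ and $V_\chi^*$ are simple over $\FF_p[G_F/H]$, with endomorphism field $\FF$. They are pairwise non-isomorphic. Indeed, the $V_\chi$ are even and the $V_\chi^*$ are odd. An isomorphism $V_\chi\simeq V_{\chi'}$ or $V_\chi^*\simeq V_{\chi'}^*$ would give $\rho^{p^a}\chi=\rho\chi'$ for some $a$, and hence $\chi=\chi'$ by (b).

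Restriction to $H$ is injective on $H^1$. By semisimplicity it follows that the equivariant homomorphism
\begin{equation}\label{surj}
(x_i^\chi,y_j^\chi)_{\chi,i,j}:\ H\longrightarrow\bigoplus_{\chi\in\cE}(V_\chi\oplus V_\chi^*)^{\dim H^1_\chi}
\end{equation}
is surjective: a simple quotient of its cokernel would give an $\FF$-linear relation among the members of one basis.

Omitting indices, we have $e(h_1h_2)=e(h_1)+e(h_2)-x(h_1)y(h_2)$ for $h_1,h_2\in H$. Thus $e$ is additive on $[H,H]$, and
\[ e(h_1h_2h_1^{-1}h_2^{-1})=x(h_2)y(h_1)-x(h_1)y(h_2). \]
By \eqref{surj}, a commutator can give any value to one $e_{ij}^\chi$ and the value zero to all the others. For $g\in[H,H]$ we also have $x(\tau g)=0$ and $e(\tau g)=e(\tau)+e(g)$. We can therefore choose $\sigma\in\tau[H,H]$ with
\begin{equation}\label{sigma}
x_i^\chi(\sigma)=0,\qquad e_{ij}^\chi(\sigma)=\langle\beta_\chi(x_i^\chi),y_j^\chi\rangle\qquad\text{for all }\chi,i,j.
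\end{equation}
Here $\langle\ ,\ \rangle$ is the Poitou--Tate pairing, and $\zeta$ is used to identify $\FF(1)$ with $\FF$. The element $\sigma$ agrees with $\tau$ on $M$ and on $F^{\rm ab}$.

All these characters and cochains factor through the Galois group of a finite extension containing $M$. By the Chebotarev density theorem, infinitely many $\fq\notin\Sigma$ have Frobenius element $\sigma$ in that group, for a suitable choice of $G_\fq$. Such a $\fq$ satisfies (i).

The maximal abelian extension of $F$ of conductor dividing $\fq$ in which $\Sigma$ splits has Galois group $(\cO_F/\fq)^\times/\cO_{F,\Sigma}^\times$. Since $\fq$ splits in $M$, this group has a quotient of order $p$. We obtain a homomorphism $u$ satisfying (ii) which vanishes on $G_v$ for all $v\in\Sigma$. By local duality we may rescale $u$ so that ${\rm inv}_\fq(u\cup c)=c({\rm Fr}_\fq)$ for every unramified $c\in H^1(G_\fq,\FF(1))$.

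It remains to prove (iii). All cohomology of $G_\fq$ in $V_\chi$ and $V_\chi^*$ vanishes, so we may compute the pairing over $S_\chi\cup\{\fq\}$. We use its description by cochains \cite[Chap.~I, \S4]{Mi}. For a $2$-cocycle $z$, choose local cochains $b_v$ with $db_v=z|_{G_v}$ and a global cochain $s$ with $ds=z\cup y$. Then, for a suitable choice of sign of the pairing,
\[ \langle z,y\rangle=\sum_{v\in S_\chi\cup\{\fq\}}{\rm inv}_v(b_v\cup y-s). \]
Take $z=u\cup x_i^\chi$ and $y=y_j^\chi$. The cocycle $u$ vanishes on $G_v$ for $v\in S_\chi$, and $x_i^\chi$ vanishes on $G_\fq$ by \eqref{sigma}. So we may take every $b_v$ to be zero, and $s=-u\cup e_{ij}^\chi$. Only $\fq$ contributes, and there $e_{ij}^\chi$ is an unramified homomorphism. Hence
\[ \langle u\cup x_i^\chi,y_j^\chi\rangle={\rm inv}_\fq(u\cup e_{ij}^\chi)=e_{ij}^\chi(\sigma). \]
Together with \eqref{sigma}, this proves (iii).
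\end{proof}

\section{The proofs of the main results}

\subsection{A bound on elementary divisors}
Both main theorems follow from the next result.

\begin{theorem}\label{key}
Let $\eta$ be a totally even character such that $\eta^{2p}$ is non-trivial on $G_{F(\mu_p)}$. Put $\rho=\bar\eta\omega^2$ and $R=\ZZ_p[\eta,\zeta]$. Let $S$ contain the places above $p$ and those at which $\eta$ ramifies, and assume that $\rho\ne\omega$ on $G_v$ for all $v\in S$. Then there are infinitely many $\chi\in\cQ_S$ with $\rho\chi\ne1$ for which
\[ X_\chi:=H^2(G_{S_\chi},R(\eta\chi)(2)) \]
has no quotient isomorphic to $R/\varepsilon R$.
\end{theorem}

\begin{proof}
We begin with some reductions. Fix a place $v_0\notin S$. Choose $\chi_1\in\cQ_S$ ramified at $v_0$ and at every place outside $S$ that divides $2\fd$. Replacing $(\eta,S)$ by $(\eta\chi_1,S_{\chi_1})$ preserves the hypotheses. It now suffices to find one $\chi\in\cQ_S$ with the required property, because $\chi_1\chi$ ramifies at the arbitrary place $v_0$. Each $\rho\chi$ also ramifies at $v_0$, and so is non-trivial on $G_{F(\mu_p)}$.

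Suppose, for a contradiction, that every $X_\chi$ has a quotient $R/\varepsilon R$. Choose $\chi_0\in\cQ_S$ for which the length of $X_{\chi_0}/\varepsilon X_{\chi_0}$ is minimal. Replacing $(\eta,S)$ by $(\eta\chi_0,S_{\chi_0})$, we may assume that $\chi_0=1$.

Next we enlarge $S$ by places $v$ with $\rho(v)\ne\omega(v)$. This shrinks $\cQ_S$ and, by \S\ref{square}, leaves the remaining modules $X_\chi$ unchanged. The complement of the proper subgroup $\ker(\rho\omega^{-1})$ generates $G_F$. So we can add such places until their Frobenius elements generate both ${\rm Cl}(F)$ and the image of $\rho$, which gives condition (b). Since $\rho$ and $\eta^{2p}$ are both non-trivial on $G_{F(\mu_p)}$, some element of this group lies in neither kernel, and we can also arrange (c). Thus Propositions \ref{test} and \ref{cheb} both apply.

Let $\cD$ be given by Proposition \ref{test} and set $\cE=\cD\cup\{1\}$. For $\chi\in\cE$ choose a diagonal matrix $A_\chi=\diag(a_1,\dots,a_r)$ for $R(\eta\chi)(2)$. This fixes bases of $H^1_\chi$ and $H^2_\chi$. Call $i$ \emph{large} if $\varepsilon$ divides $a_i$. Put $b_i=\varepsilon$ if $i$ is large and $b_i=a_i$ otherwise, and set
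\[ \ell(\chi):=\sum_i\val(b_i). \]
By our assumptions, each $\chi\in\cE$ has a large index and satisfies $\ell(\chi)\ge\ell(1)$.

Define $\beta_\chi:H^1_\chi\to H^2_\chi$ by the following diagonal matrix. Its $i$-th entry is zero if $i$ is not large. If $i$ is large, the entry is the reduction of
\[ 1-a_i/\varepsilon\quad\text{if }\chi=1,\qquad\qquad-a_i/\varepsilon\quad\text{if }\chi\in\cD. \]
Choose $\fq$ and $u$ by Proposition \ref{cheb}, avoiding the finitely many exceptions in Proposition \ref{test}, and put $\kappa=\zeta^u$.

We now compute the twisted $L$-values. Let $\Delta=\langle\delta\rangle$ have order $p$, and let $G_F$ act on $R[\Delta]$ through $\delta^u$. A minimal complex for $R[\Delta](\eta\chi)(2)$ over $G_{S_\chi\cup\{\fq\}}$ reduces modulo $\delta-1$ to a minimal complex for $R(\eta\chi)(2)$. Lifting the chosen bases, we obtain a matrix of the form
\[ A_\chi+(\delta-1)B_\chi,\qquad B_\chi\in M_r(R[\Delta]). \]
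Base change to $\FF[\Delta]/(\delta-1)^2$ shows that the reduction of $B_\chi$ is the connecting map of the self-extension of $V_\chi$ defined by $u$. This map is $x\mapsto u\cup x$, which is $\beta_\chi$.

Setting $\delta=\zeta$ gives a matrix for $R(\eta\kappa\chi)(2)$, namely
\[ A_\chi+\varepsilon B_\chi(\zeta)=\diag(b_1,\dots,b_r)\cdot C_\chi,\qquad C_\chi\in M_r(R). \]
Consider $C_\chi$ modulo the maximal ideal. If $i$ is not large, then $\varepsilon/a_i$ is not a unit, so the $i$-th row is the $i$-th standard vector. If $i$ is large, then the $i$-th row is the $i$-th standard vector for $\chi=1$ and is zero for $\chi\in\cD$. Thus $\det C_1$ is a unit, while $\det C_\chi$ is not a unit for $\chi\in\cD$. By Proposition \ref{det},
\[ \val L_S(-1,\eta\kappa\chi)>\ell(\chi)\ge\ell(1)=\val L_S(-1,\eta\kappa)\qquad\text{for all }\chi\in\cD. \]
This contradicts Proposition \ref{test}.
\end{proof}

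\subsection{The proof of Theorem \ref{MT1}}\label{pf1}
We recall the congruences of Deligne and Ribet \cite{DR}. Let $\Sigma$ contain the places above $p$, and let $\mathcal N$ be the $p$-adic cyclotomic character. For each $c\in G_\Sigma^{\rm ab}$ there is a $\ZZ_p$-valued measure $m_c$ on $G_\Sigma^{\rm ab}$ with
\[ \int\varphi\,\mathcal N^j\,dm_c=(1-\varphi(c)\mathcal N(c)^j)\,L_\Sigma(1-j,\varphi) \]
for all $j\ge1$ and all characters $\varphi$ of $G_\Sigma$. So if $\bar\varphi\omega^j\ne1$, then $L_\Sigma(1-j,\varphi)$ is integral and its reduction depends only on $\bar\varphi\omega^j$.

Choose $\chi_1\in\cQ$ with local components $\chi_v$ for $v\in S$. Replacing $(\psi,S)$ by $(\psi\chi_1,S_{\chi_1})$, we may assume that every $\chi_v$ is trivial. The added places satisfy (i) automatically, since $\chi_1$ ramifies there. For the implication from (ii) to (i), we take $\chi_1$ to be the character in (ii).

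Let $\eta$ be the character of order prime to $p$ with reduction $\bar\psi\omega^{k-2}$. It is totally even, and $\rho=\bar\eta\omega^2=\bar\psi\omega^k$. The hypothesis on $\bar\psi^2$ says that $\eta^2$, and hence $\eta^{2p}$, is non-trivial on $G_{F(\mu_p)}$. In particular $\rho\chi\ne1$ for all $\chi\in\cQ_S$. The congruences and Proposition \ref{det} give
\begin{equation}\label{crit}
L_S(1-k,\psi\chi)\text{ is a unit}\iff H^2(G_{S_\chi},V_\chi)=0.
\end{equation}

Assume (i). Then Theorem \ref{key} applies. Here $\varepsilon$ is a uniformizer of $R$, so $X_\chi=0$ for infinitely many $\chi\in\cQ_S$. By \eqref{crit} this gives (iii), which clearly implies (ii).

Assume (ii), so that $H^2(G_S,V_1)=0$. Since $H^0(G_S,V_1^*)=0$, the Poitou--Tate sequence shows that $H^2(G_v,V_1)=0$ for all $v\in S$. By local duality this is (i).\qed

\subsection{The proof of Theorem \ref{MT2}}
After twisting $\theta$ by an element of $\cQ$, we may assume that it is non-trivial on $G_v$ for all $v\mid p$. Let $S$ consist of these places and those at which $\theta$ ramifies. Let $\eta_0$ be the character of order prime to $p$ with reduction $(\bar\theta\omega)^{-1}$. Then $\eta_0$ is totally even, and $\rho=\bar\eta_0\omega^2=\omega\bar\theta^{-1}$ differs from $\omega$ on $G_v$ for each $v\in S$.

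Let $\Gamma_\infty$ be the Galois group of the cyclotomic $\ZZ_p$-extension of $F$, and $\kappa_0$ a character of $\Gamma_\infty$ of order $p^2$. Theorem \ref{key} applies to $\eta=\eta_0\kappa_0$. Let $\chi$ be any of the infinitely many characters that it provides.

Put $\Lambda=\ZZ_p[\eta_0][[\Gamma_\infty]]$, with its tautological Galois action, and let $A$ be a matrix for $\Lambda(\eta_0\chi)(2)$ over $G_{S_\chi}$. Suppose that $p$ divides $\det A$. As $\Lambda/p$ is a discrete valuation ring, the cokernel of $A$ then surjects onto $\Lambda/p$. Base change along $\kappa_0$ gives a surjection from $X_\chi$ onto $R/pR$, and hence onto $R/\varepsilon R$. This is impossible.

So $\det A$ is not divisible by $p$. By Proposition \ref{det} and Weierstrass preparation,
\[ \val L_S(-1,\eta_0\chi\kappa')=\val\kappa'(\det A) \]
tends to zero as the order of the character $\kappa'$ of $\Gamma_\infty$ grows. These numbers are values of the $S$-truncated $p$-adic $L$-function of the Teichm\"uller lift of $\omega(\bar\theta\chi)^{-1}$. That function, and with it the primitive one, therefore has $\mu$-invariant zero. By \cite[Th.~1.4]{Wi1} this analytic invariant vanishes if and only if $\mu(\theta\chi)$ does.\qed

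\subsection{The proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{MC1}]
Choose a prime $\ell\equiv1\pmod{2n}$ that is prime to $p\fd$ and to the conductor of $\psi$. Let $\varphi$ be the restriction to $G_F$ of a Dirichlet character of conductor $\ell$ and order $n$. It is totally even and has order $n$ on the inertia group at a place $v\mid\ell$. Since $n>2$ is prime to $p$, the character $(\bar\psi\bar\varphi)^2$ ramifies at $v$, and so is not a power of $\omega$. Apply Theorem \ref{MT1} to $\psi\varphi$, with $\chi_v=1$ at this place. Each resulting character $\varphi\chi$ has order exactly $n$, because $n$ is even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MC2}]
Put $\rho=\bar\theta$ if $\theta$ is even and $\rho=\omega\bar\theta^{-1}$ if $\theta$ is odd. Apply Theorem \ref{MT1} with $k=2$ to the Teichm\"uller lift of $\rho\omega^{-2}$. By \eqref{crit} and \S\ref{square}, there are infinitely many $\chi\in\cQ$ for which $V_\chi$ has no cohomology over $G_{S_\chi}$, and $V_\chi^*$ has no $G_v$-invariants for $v\in S_\chi$.

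Both properties persist over the $n$-th cyclotomic layer $F_n$. For the first, use Shapiro's lemma and filter the induced module by copies of $V_\chi$. For the second, note that the characters have order prime to $p$.

The group $A_n(\theta\chi)$ vanishes if and only if $H^1(F_n,\FF(\bar\theta\chi))$ has no non-zero class that is everywhere unramified. If $\theta$ is even, then $\FF(\bar\theta\chi)=V_\chi$ and there is no such class. If $\theta$ is odd, then $\FF(\bar\theta\chi)=V_\chi^*$. An unramified class is then locally trivial above $S_\chi$, because the local invariants vanish. By Poitou--Tate duality it is zero. This proves (i).

For (ii), choose $\chi$ as in (i) such that $M_1=F_\chi$ is not contained in $F_\theta(\mu_p)$. Then
\[ A_0(\theta|_{G_{M_1}})\simeq A_0(\theta)\oplus A_0(\theta\chi)=A_0(\theta), \]
and $\theta|_{G_{M_1}}$ again satisfies the hypotheses. Now iterate.
\end{proof}

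\begin{proof}[Proof of Corollary \ref{MC3}]
Choose a prime $\ell\equiv5\pmod8$ prime to $p\fd$, and let $\theta$ be the restriction to $G_F$ of a quartic Dirichlet character of conductor $\ell$. Then $\theta$ is totally odd and $\bar\theta^2$ ramifies above $\ell$, so Corollary \ref{MC2}(i) applies. For each resulting $\chi$, the field $K=F_{\theta\chi}$ is a cyclic quartic CM-extension of $F$. Since $p\equiv3\pmod4$, the minus part of $\ZZ_p[\Gal(K/F)]$ is $\ZZ_p[\theta\chi]$. The minus part of the $p$-class group of the $n$-th cyclotomic layer of $K$ is therefore $A_n(\theta\chi)=0$.
\end{proof}

\end{document}
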